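\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand\A{\mathbb A}
\newcommand\C{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cC{\mathcal C}
\newcommand\cO{\mathcal O}
\newcommand\cQ{\mathcal Q}
\newcommand\fa{\mathfrak a}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\ev{\operatorname{ev}}
\newcommand\csm{c^{\mathrm{SM}}}

\title[Severi degrees as Chern numbers]{Severi degrees as Chern numbers of moduli of sheaves and of quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

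\begin{abstract}
The number of curves of any class and any geometric genus through general points of a del Pezzo surface is shown to be a Chern number of a moduli space of one-dimensional sheaves. The moduli space does not depend on the genus, and for the plane the formula is an integral over the moduli space of an acyclic quiver. The reason is that the Jacobians of the curves being counted represent a Chern class. We deduce this from a localization theorem for Chern-Schwartz-MacPherson classes. The same theorem relates the Chern classes of an arbitrary Lagrangian fibration to its singular fibers, and extends Beauville's form of the Yau-Zaslow formula to all genera, imprimitive classes included.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the result}

Let $S$ be a complex del Pezzo surface and let $\beta \in H_2(S,\Z)$ be a non-zero effective class, of arithmetic genus $p$. For $g \geqslant 0$, put
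\[ n \coloneqq -K_S\cdot\beta-1+g\,,\]
and let $N_{g,\beta}$ be the genus $g$ Gromov-Witten invariant with $n$ point insertions. It is a Severi degree: it counts the integral curves of class $\beta$ and geometric genus $g$ through $n$ general points.

Let $M$ be the moduli space of stable one-dimensional sheaves on $S$ of class $\beta$ and holomorphic Euler characteristic $1$. It is smooth and projective, and taking supports defines a morphism $\pi\colon M\to|\beta|$ whose fiber over a smooth connected curve is its Jacobian. There are two natural divisor classes on $M$: the pull-back $H$ of the hyperplane class, and a determinant class $\Theta$ restricting to the theta divisor on Jacobians.

\begin{thm}\label{thm_numbers}
For every $S$, every $\beta$ and every $g\geqslant 0$, we have
\[ N_{g,\beta}=\frac{1}{g!}\int_M c(T_M)\left(\frac{H}{1+H}\right)^{n}\Theta^g\,.\]
\end{thm}

\textbf{Example:} For curves of degree $d$ in $\PP^2$, the formula becomes a tautological integral over a moduli space of representations of the acyclic quiver
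\begin{center}
\begin{tikzcd}[column sep=large]
m \arrow[r,shift left=2]\arrow[r]\arrow[r,shift right=2] &
2m+d \arrow[r,shift left=2]\arrow[r]\arrow[r,shift right=2] & m+d\,,
\end{tikzcd}
\end{center}
with $m$ large and prime to $d$, see Corollary \ref{cor_quiver}. A single quiver moduli space therefore computes the Severi degrees of degree $d$ plane curves in all genera.

Theorem \ref{thm_numbers} comes from an equality of homology classes. Choose a general linear subspace $\Lambda\subset|\beta|$ of codimension $n$ and let $\delta\coloneqq p-g$. The variety $X\coloneqq\pi^{-1}(\Lambda)$ is smooth of dimension $2\delta+g$. If $C\in\Lambda$ is integral of geometric genus $g$, the direct images of line bundles on its normalization $\tilde C$ form a subvariety $P_C\subset X$ isomorphic to the Jacobian of $\tilde C$. We leave aside one elementary exceptional case, described in Section \ref{gw_side}.

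\begin{thm}\label{thm_cycles}
With rational coefficients, $c_j(T_X)=0$ for $j>2\delta$, and
\[ c_{2\delta}(T_X)\cap[X]=\sum_C\,[P_C]\,,\]
where $C$ runs over the $N_{g,\beta}$ integral curves of geometric genus $g$ in $\Lambda$.
\end{thm}

No ampleness is required of $\beta$, so $\Lambda$ usually contains reducible curves, non-reduced curves and curves with complicated singularities. Our argument does not need a description of the fibers over such curves. For this reason it also applies to any Lagrangian fibration. Below, $\csm_k$ is the $k$-dimensional component of the Chern-Schwartz-MacPherson class.

\begin{thm}\label{thm_lagrangian}
Let $M$ be a projective holomorphic symplectic manifold of dimension $2p$, let $\pi\colon M\to B$ be a surjective morphism to a projective variety with Lagrangian general fibers, and let $H$ be the pull-back of a very ample class on $B$. Let $0\leqslant k\leqslant p$, and let $\Lambda\subset B$ be the intersection of $k$ general hyperplane sections. Then $\csm_k(\pi^{-1}(b))\in H_{2k}(M,\Q)$ vanishes for all but finitely many $b\in\Lambda$, and
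\[ H^k\,c_{2p-2k}(T_M)\cap[M]=\sum_{b\in\Lambda}\csm_k(\pi^{-1}(b))\,.\]
\end{thm}

For sheaves on a K3 surface, this leads to a weighted count of genus $g$ curves which is given by the Bryan-Leung series whether or not the class is primitive, see Theorem \ref{thm_k3}.

\subsection{Origin of the result}

The Gromov-Witten/Kronecker correspondence \cite{GPS,GP} identifies counts of rational curves with Euler characteristics of quiver moduli spaces. Reineke and Weist \cite{RW} found such an identity for plane curves through general points with maximal tangency to a line. Bousseau \cite{Bou} explained and generalized it by trading the points for blow-ups. He also obtained a statement in all genera, based on \cite{Bou20} and developed further in \cite{BW}.

In these higher genus statements the number of points stays the same as in genus $0$, and the $g$ additional dimensions are absorbed by the Hodge class $\lambda_g$. The invariants refine the count of rational curves, but they do not count the curves of genus $g$ through $g$ additional points. Our starting point was to ask whether those curves can be seen on the Donaldson-Thomas side.

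There is a clear obstacle. As Beauville showed in his proof of the Yau-Zaslow formula \cite{Bea}, an Euler characteristic counts rational curves because every curve of positive genus contributes zero. We get around it by changing the Chern class. Once $\Lambda$ is small enough to contain no curve of genus less than $g$, the last $g$ Chern classes of $X$ vanish. The next one detects the curves of genus $g$ and ignores all others. For $g=0$, Theorems \ref{thm_numbers} and \ref{thm_cycles} reduce to Beauville's argument, and their new content is for $g>0$.

We do not treat tangency conditions or the $q$-refinement. For maximal tangency to a line, for instance, curves containing the line satisfy all the conditions while having too small a genus, and the hypothesis of our localization theorem fails.

\subsection{Technical content}

The group $\Pic^0(C)$ acts on the fiber of $\pi$ over $C$. Every orbit in $X$ has first Betti number at least $2g$, with equality exactly for the $P_C$. Theorem \ref{thm_localization} says, for any projective variety with commuting vertical vector fields, that in this situation the larger orbits do not contribute to $\csm_g$.

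The difficulty, absent for $g=0$, is that $\csm_g$ of a locally closed subset depends on its closure. Knowing the orbits on a stratum is not enough, as the example in Section \ref{loc_statement} shows. We therefore argue by induction on $g$. The vanishing of $\csm_{g-1}$ on boundary divisors shows that $\csm_g$ of a stratum is a linear form on the pure part of the cohomology of the stratum itself. After shrinking and an \'etale cover, the stratum is a family of commutative groups. Multiplication by $2$ then scales the linear form by a factor too large to be an eigenvalue.

\subsection{Relation with other works}

Severi degrees of rational surfaces can be computed by degeneration \cite{CH,Vak,CP}. The closest earlier sheaf-theoretic description is that of Kool, Shende and Thomas \cite{KST}, refined in \cite{GS}. It counts possibly reducible $\delta$-nodal curves through the Euler characteristics of $\delta+1$ relative Hilbert schemes, and it needs the linear subsystem to avoid non-reduced curves. For plane curves this means $\delta\leqslant 2d-2$ \cite{KS}. Theorem \ref{thm_numbers} holds for all $\delta$.

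For $k=p-1$ and semistable singular fibers, Theorem \ref{thm_lagrangian} is the computation behind Sawon's formula for the degree of the discriminant \cite{Saw}. Voisin \cite{Voi} studies the classes $H^kc_j$ of a Lagrangian fibration through the loci where $d\pi$ drops rank. She proves vanishing results in the Chow ring, and positivity results under assumptions on the dimensions of these loci. What Theorem \ref{thm_lagrangian} adds is a formula valid for arbitrary fibers.

Cao, Oberdieck and Toda \cite{COT} computed the Fujiki constants of the Chern classes of Hilbert schemes of K3 surfaces, and noticed that they agree with the curve counts of Bryan and Leung \cite{BL}. Theorem \ref{thm_k3} gives a geometric reason for this agreement.

Two of our tools are borrowed. Bounding the dimension of a stratum by the size of an abelian variety acting on its fibers is Ng\^o's $\delta$-regularity \cite{Ngo}, used for sheaves on del Pezzo surfaces in \cite{MS}. Separating classes by their eigenvalues under multiplication by an integer is classical for abelian varieties, see \cite{Bea86}.

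\subsection{Notations}
Varieties are reduced and defined over $\C$, but may be reducible. Homology and cohomology have rational coefficients unless others are indicated. For a projective curve $C$, possibly non-reduced, $a(C)$ is the sum of the geometric genera of the irreducible components of $C_{\mathrm{red}}$.

\subsection{Plan of the paper}
Section \ref{section_main} sets up both sides and states the main result for an arbitrary holomorphic Euler characteristic. Section \ref{section_localization} proves the localization theorem and involves neither curves nor sheaves. Section \ref{section_orbits} determines the orbits in the moduli space, and Section \ref{section_end} concludes. Lagrangian fibrations and K3 surfaces are treated in Section \ref{section_lagrangian}, and Section \ref{section_examples} contains examples.

\section{Main result}\label{section_main}

\subsection{The Gromov-Witten side}\label{gw_side}

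We keep $S$, $\beta$, $g$, $n$ as in the Introduction, and set
\[ N_{g,\beta}\coloneqq\int_{[\overline M_{g,n}(S,\beta)]^{\mathrm{virt}}}\prod_{i=1}^n\ev_i^*(\mathrm{pt})\,.\]
We call $(S,\beta,g)$ \emph{exceptional} if $K_S^2=1$, $\beta=-K_S$, $g=0$ and the pencil $|\beta|$ has a cuspidal member. Such a member counts twice in $N_{0,\beta}=12$. In all other cases, $N_{g,\beta}$ is the number of integral curves of class $\beta$ and geometric genus $g$ through $n$ general points \cite[\S 4]{Vak}.

Let $V_{g,\beta}\subset|\beta|$ be the variety of integral curves of geometric genus $g$. Its dimension is at most $n$, see Lemma \ref{lem_severi}. The hyperplanes defined by $n$ general points have no common point on a given subvariety of dimension less than $n$. They meet $V_{g,\beta}$ transversally, by generic smoothness of the map from the $n$-th fiber power of the universal curve over $V_{g,\beta}$ to $S^n$. Outside the exceptional case, we thus have
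\begin{equation}\label{eq_degree}
N_{g,\beta}=\#(V_{g,\beta}\cap\Lambda)
\end{equation}
for a general linear subspace $\Lambda\subset|\beta|$ of codimension $n$.

\subsection{The sheaf side}\label{sheaf_side}

Fix an ample class $A$ on $S$ and an integer $\chi$. The slope of a pure one-dimensional sheaf $F$ is $\chi(F)/(A\cdot c_1(F))$. We assume that semistable sheaves with $c_1(F)=\beta$ and $\chi(F)=\chi$ are stable, which is automatic for $\chi=1$. Let $M$ be their moduli space \cite{HL}. It is projective, and Fitting supports define $\pi\colon M\to|\beta|$. We write $M_C$ for the reduced fiber over $C$, and $H\coloneqq\pi^*c_1(\cO(1))$.

\begin{lem}\label{lem_smooth}
The scheme $M$ is smooth of pure dimension $\beta^2+1$.
\end{lem}

\begin{proof}
Suppose that $F'$ is the image of a non-zero map $F\to F\otimes K_S$. As a quotient of $F$, it has slope at least that of $F$. Since $-K_S$ is ample, the subsheaf $F'\otimes K_S^{-1}\subset F$ has strictly larger slope, contradicting stability. Hence $\Ext^2(F,F)=0$ by Serre duality, and $\dim\Ext^1(F,F)=\beta^2+1$ by Riemann-Roch.
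\end{proof}

A class $u\in K(S)\otimes\Q$ with $\chi(F\otimes u)=0$ for $F\in M$ defines a determinant class $\lambda(u)\in H^2(M)$ \cite[Theorem 8.1.5]{HL}. Its pull-back to the base $T$ of a family $\mathcal F$ is $c_1(R\mathrm{pr}_{T*}(\mathcal F\otimes u))$. We choose such a $u$ of rank $-1$, for instance
\[ u=-[\cO_S]+\frac{\chi}{A\cdot\beta}\big([\cO_S]-[\cO_S(-A)]\big)\,,\]
and we put $\Theta\coloneqq\lambda(u)$.

Let $C\in V_{g,\beta}$ and let $\nu\colon\tilde C\to S$ be its normalization. For $L$ a line bundle of degree $\chi+g-1$ on $\tilde C$, the sheaf $\nu_*L$ has rank one on an integral curve, so it is stable. These sheaves form the subvariety $P_C\subset M_C$.

\begin{lem}\label{lem_theta}
We have $\int_{P_C}\Theta^g=g!$.
\end{lem}

\begin{proof}
The map $L\mapsto\nu_*L$ is injective. Let $\mathcal P$ be a Poincar\'e bundle normalized at a point of $\tilde C$. Grothendieck-Riemann-Roch gives $c_1(R\mathrm{pr}_*(\mathcal P\otimes\nu^*u))=-\mathrm{rk}(u)\,\theta=\theta$, where $\theta$ is the principal polarization, and $\int\theta^g=g!$.
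\end{proof}

\subsection{Quiver construction}\label{quiver}

Take $S=\PP^2$ and $\beta=d$. Let $Q$ be the quiver with vertices $1,2,3$, three arrows $1\to2$ and three arrows $2\to3$. For $m$ prime to $d$, consider the dimension vector $(m,2m+d,m+d)$. A representation is the same as a pair of maps
\[ V_1\otimes\cO(-2)\to V_2\otimes\cO(-1)\to V_3\otimes\cO\,.\]
Six quadratic relations express that this is a complex, and then it has the class of a one-dimensional sheaf of degree $d$ with $\chi=m+d$.

We use two facts from \cite[\S\S 7--8]{ABCH} and \cite{BMW,Woo} about the usual half-plane of Bridgeland stability conditions on $\PP^2$. First, on a fixed half-disc, stable objects of this class are the King-stable representations satisfying the relations, and the King parameters which occur fill an open cone. Second, outside a semicircle, stable objects are stable sheaves. Twisting by $\cO(1)$ translates the semicircle and replaces $m$ by $m+d$. So for $m$ large the half-disc lies outside the semicircle.

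Fix such an $m$, and a general King parameter in this cone. The dimension vector is primitive, so the moduli space $\cQ$ of representations of $Q$, without relations, is smooth and projective and carries universal bundles $V_1,V_2,V_3$ \cite{Kin}. The space $M$ for $\chi=m+d$ is the zero scheme of a section of
\[ R\coloneqq\mathcal Hom(V_1,V_3)^{\oplus6}\,,\]
and $\dim\cQ-\operatorname{rk}R=d^2+1=\dim M$.

\subsection{Statement of the main result}

The next statement contains Theorems \ref{thm_numbers} and \ref{thm_cycles}.

\begin{thm}\label{thm_main}
Let $M$, $H$, $\Theta$ be as in Section \ref{sheaf_side}. Then
\begin{equation}\label{eq_numbers}
N_{g,\beta}=\frac{1}{g!}\int_M c(T_M)\left(\frac{H}{1+H}\right)^{n}\Theta^g\,.
\end{equation}
Suppose that $(S,\beta,g)$ is not exceptional. Let $\Lambda\subset|\beta|$ be general of codimension $n$, let $X=\pi^{-1}(\Lambda)$ and let $\delta=p-g$. Then $c_j(T_X)=0$ for $j>2\delta$, and
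\begin{equation}\label{eq_cycles}
c_{2\delta}(T_X)\cap[X]=\sum_{C\in V_{g,\beta}\cap\Lambda}[P_C]\quad\text{in }H_{2g}(X)\,.
\end{equation}
\end{thm}

In particular the integral in \eqref{eq_numbers} does not depend on $\chi$, $A$ or $u$.

\begin{cor}\label{cor_quiver}
In the setting of Section \ref{quiver}, let $v_i\coloneqq c_1(V_i)$ and $h\coloneqq v_1-v_2+v_3$. For all $g\geqslant0$, we have
\[ N_{g,d}=\frac1{g!}\int_{\cQ}c(T_{\cQ})\,\frac{c_{\mathrm{top}}(R)}{c(R)}\left(\frac{h}{1+h}\right)^{3d-1+g}\left(\frac{m\,v_3-(m+d)\,v_1}{d}\right)^{g}.\]
\end{cor}

\section{Localization of Chern classes on the smallest orbits}\label{section_localization}

\subsection{Statement}\label{loc_statement}

A constructible subset $Z$ of a projective variety $X$ has Chern-Schwartz-MacPherson classes $\csm_k(Z)\in H_{2k}(X)$ \cite{Mac}. We need three properties.
\begin{itemize}
\item[(C1)] They are additive under disjoint unions.
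\item[(C2)] If a morphism $f\colon X'\to X$ of projective varieties maps $Z'$ onto $Z$, and every point of $Z$ has exactly $e$ preimages in $Z'$, then $f_*\csm_k(Z')=e\,\csm_k(Z)$.
\item[(C3)] If $X$ is smooth of pure dimension $N$ and $D\subset X$ is a simple normal crossing divisor, possibly empty, then $\csm_k(X\setminus D)=c_{N-k}(T_X(-\log D))\cap[X]$, see \cite{Alu}.
\end{itemize}

Fix a projective variety $B$ and a coherent sheaf $\fa$ on $B$. An \emph{$\fa$-variety} is a projective variety $X$ with a morphism $\pi\colon X\to B$ and an $\cO_B$-linear map
\[ \fa\to\pi_*\mathcal Der_{\cO_B}(\cO_X)\]
whose image consists of commuting vector fields. These fields are vertical and $\pi$ is proper. Hence a section of $\fa$ over an open set $B'\subset B$ has a holomorphic flow on $\pi^{-1}(B')$, defined for all complex times and preserving each fiber.

Let $X_b$ be the reduced fiber over $b\in B$. The Zariski closure $G_b\subset\Aut^0(X_b)$ of the group formed by the flows is a connected commutative algebraic group. The \emph{orbit} of $x\in X_b$ is $G_b\cdot x$, and we put
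\[ r(x)\coloneqq b_1(G_b\cdot x)\,.\]
A subset of $X$ is \emph{invariant} if it is a union of orbits.

\begin{thm}\label{thm_localization}
Let $k\geqslant0$ and let $X$ be an $\fa$-variety with $r\geqslant 2k$ everywhere. If $Z\subset X$ is an invariant constructible subset on which $r>2k$, then $\csm_k(Z)=0$ in $H_{2k}(X)$.
\end{thm}

The hypothesis outside $Z$ cannot be removed. Let $Y$ be an abelian surface, and let $X\to\PP^1$ be the blow-up of $Y\times\PP^1$ at a point of $Y\times\{\infty\}$, with exceptional divisor $E$. Translation fields vanishing over $\infty$ lift to $X$, and $r=4$ on $Z=Y\times\A^1$. However, (C3) shows that $\csm_1(Z)\cdot E$ is the Euler characteristic of $\A^2$, which is $1$.

\subsection{Summary of the proof of Theorem \ref{thm_localization}}
Section \ref{compactifications} collects the operations that preserve $\fa$-varieties. Section \ref{boundary} uses the case $k-1$ to get rid of the boundary. In Section \ref{generic} we replace an open part of $Z$ by a group scheme, and in Section \ref{doubling} we prove the vanishing for this part. Section \ref{loc_end} ends the proof by induction on $\dim Z$.

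\subsection{Equivariant compactifications}\label{compactifications}

A connected commutative algebraic group $G$ retracts onto its maximal compact subgroup, a torus of real dimension $b_1(G)$. So multiplication by $2$ is finite \'etale of degree $2^{b_1(G)}$ and acts by $2^j$ on $H^j(G)$. The number $b_1$ does not increase when we pass to a connected closed subgroup or to a quotient. These remarks apply to orbits, which are quotients of the groups $G_b$.

The stabilizer in $G_b$ of a closed subset is closed. Hence a closed subvariety of an $\fa$-variety is invariant if and only if the flows preserve it, that is, if and only if the vector fields preserve its ideal. It is then an $\fa$-variety with the same orbits. Irreducible components, singular loci and closures of invariant constructible subsets are preserved by the flows, so they are invariant. A locally closed subset preserved by the flows is invariant, being a difference of two closed ones.

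We call a $B$-morphism of $\fa$-varieties \emph{equivariant} if it commutes with the flows.

\begin{lem}\label{lem_monotone}
An equivariant morphism $f\colon X'\to X$ maps orbits onto orbits, and $r(x')\geqslant r(f(x'))$.
\end{lem}

\begin{proof}
The Zariski closure of the flows in $\Aut^0(X'_b)\times\Aut^0(X_b)$ surjects onto both $G'_b$ and $G_b$, and $f$ commutes with its action. So the orbit of $f(x')$ is a quotient group of the orbit of $x'$.
\end{proof}

\begin{lem}\label{lem_resolution}
Let $U$ be a smooth dense invariant open subset of an irreducible $\fa$-variety $X$. There are a smooth $\fa$-variety $\tilde X$ and an equivariant birational morphism $\tilde X\to X$, which is an isomorphism over $U$, such that $\tilde X\setminus U$ is a simple normal crossing divisor.
\end{lem}

\begin{proof}
Take the canonical desingularization of $X$, followed by the canonical principalization of the ideal of the complement of $U$ \cite{BM}. The centers of these procedures are preserved by local analytic isomorphisms, and in particular by the flows. At each step the vector fields therefore preserve the ideal of the center, and they lift to the blow-up.
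\end{proof}

\subsection{Removing the boundary}\label{boundary}

From now on we argue by induction on $k$: if $k\geqslant1$, we assume Theorem \ref{thm_localization} for $k-1$.

\begin{lem}\label{lem_boundary}
Let $X$ be a smooth connected $\fa$-variety with $r\geqslant2k$, and let $U$ be an invariant open subset whose complement $D$ is a simple normal crossing divisor. If $\gamma\in H^{2k}(X)$ restricts to zero on $U$, then $\langle\gamma,\csm_k(U)\rangle=0$.
\end{lem}

\begin{proof}
For $k=0$ we have $\gamma=0$. For $k\geqslant1$, by \cite[8.2.8]{Del3}, the class $\gamma$ is a sum of Gysin images $\iota_{i*}\gamma_i$, where $\iota_i\colon D_i\to X$ are the components of $D$ and $\gamma_i\in H^{2k-2}(D_i)$. Let $\partial D_i\subset D_i$ be the intersection with the other components. There is an exact sequence
\[ 0\to\cO_{D_i}\to T_X(-\log D)|_{D_i}\to T_{D_i}(-\log\partial D_i)\to0\,.\]
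Together with (C3) and the projection formula, it gives
\[ \langle\iota_{i*}\gamma_i,\csm_k(U)\rangle=\langle\gamma_i,\csm_{k-1}(D_i\setminus\partial D_i)\rangle\,.\]
Now $D_i$ is an $\fa$-variety on which $r\geqslant2k>2(k-1)$, and $D_i\setminus\partial D_i$ is invariant. The right-hand side vanishes by the induction hypothesis.
\end{proof}

\subsection{Generic structure}\label{generic}

\begin{lem}\label{lem_generic}
Let $X$ be a smooth connected $\fa$-variety and let $Z$ be a non-empty invariant open subset on which $r>2k$. There are a non-empty open subset $U\subset Z$, a $B$-morphism $U\to W_0$ with invariant fibers, and a finite \'etale cover $W\to W_0$ of smooth connected quasi-projective varieties, such that $J\coloneqq U\times_{W_0}W$ has the following properties.
\begin{itemize}
\item[(i)] It is a smooth commutative group scheme over $W$ with connected fibers, and each flow acts on each fiber by translations by a one-parameter subgroup.
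\item[(ii)] The map $J\to W$ is a topological fiber bundle whose fibers have first Betti number $\rho>2k$, and $[2]\colon J\to J$ is finite \'etale of degree $2^\rho$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X\to T\to B$ be the Stein factorization and let $K=\C(T)$. The generic fiber $X_K$ is smooth, projective and geometrically connected. The field $K$ is algebraic over $\C(\pi(X))$, so our vector fields are $K$-linear. They span a commutative subalgebra $\mathfrak h$ of the Lie algebra of $\Aut^0(X_K)$. Let $\Gamma$ be the smallest closed subgroup whose Lie algebra contains $\mathfrak h$. It is connected. It is commutative, because it lies in the center of the centralizer of $\mathfrak h$. It preserves $Z_K$, because the Lie algebra of the stabilizer of $X_K\setminus Z_K$ contains $\mathfrak h$.

By Rosenlicht's theorem \cite{Ros}, some dense $\Gamma$-stable open subset of $Z_K$ has a geometric quotient. Spread this out over a dense open subset of $T$. We obtain a smooth commutative group scheme $\Gamma$ with connected fibers, whose Lie algebra contains our vector fields, an open subset $U\subset Z$, and a $T$-morphism $U\to W_0$ whose fibers are the orbits of the groups $\Gamma_t$. On $X_t$ the flows lie in the image of $\Gamma_t$, and so does their Zariski closure. Therefore each fiber of $U\to W_0$ is invariant. It is a torsor under a quotient group of $\Gamma_t$, and the orbits it contains are cosets of connected closed subgroups. Its first Betti number is thus larger than $2k$.

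The generic fiber of $U\to W_0$ acquires a point over a finite extension of $\C(W_0)$, and there it becomes a quotient group of $\Gamma$. After shrinking $W_0$, this gives $W$ and (i). A further shrinking gives (ii), by generic topological triviality \cite{Ver}.
\end{proof}

\subsection{Multiplication by two}\label{doubling}

\begin{prop}\label{prop_doubling}
In the situation of Lemma \ref{lem_generic}, assume that $r\geqslant2k$ on $X$. Then $\csm_k(U)=0$ in $H_{2k}(X)$.
\end{prop}

\begin{proof}
Choose a projective compactification $\overline W$ of $W$, and view $X\times\overline W$ as an $\fa$-variety through its first factor. It contains $J$ as a smooth irreducible invariant locally closed subset. Applying Lemma \ref{lem_resolution} to the closure gives a smooth $\fa$-variety $X_1\supset J$ with simple normal crossing boundary, and an equivariant morphism $X_1\to X$. By (C2), it suffices to show that $\csm_k(J)=0$ in $H_{2k}(X_1)$.

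Make $(X_1\times_BX_1)_{\mathrm{red}}$ into an $\fa$-variety by letting a section $v$ act as $(v,2v)$. By (i), the flows preserve the graph of $[2]\colon J\to J$. Applying Lemma \ref{lem_resolution} to its closure gives a second smooth $\fa$-variety $X_2\supset J$ with simple normal crossing boundary. It comes with morphisms
\[ f_1,f_2\colon X_2\to X_1\]
extending the identity and $[2]$ respectively, and $f_1$ is equivariant. By Lemma \ref{lem_monotone}, we have $r\geqslant2k$ on $X_1$ and on $X_2$.

The groups $H^{2k}(X_1)$ and $H^{2k}(X_2)$ have the same image $V$ in $H^{2k}(J)$, namely the part of weight $2k$ \cite[3.2.17]{Del2}. In particular $[2]^*$ preserves $V$. By Lemma \ref{lem_boundary}, pairing with $\csm_k(J)\in H_{2k}(X_i)$ defines a linear form $I_i$ on $V$, for $i=1,2$. Applying (C2) to $f_1$ and to $f_2$, we get
\[ I_2=I_1\,,\qquad I_2\circ[2]^*=2^\rho I_1\,.\]
So $I_1$ vanishes on the image of $[2]^*-2^\rho\colon V\to V$.

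On the other hand, $[2]^*$ acts by $2^j$ on the $j$-th direct image of $\Q$ under $J\to W$. By the Leray spectral sequence, its eigenvalues on $H^{2k}(J)$ are among $1,2,\dots,2^{2k}$. Since $\rho>2k$, the operator $[2]^*-2^\rho$ is invertible on $V$. Hence $I_1=0$, which means that $\csm_k(J)=0$ in $H_{2k}(X_1)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm_localization}}\label{loc_end}

We use a second induction, on $\dim Z$. Let $Y$ be an irreducible component of the closure $\overline Z$. Remove from $Y$ the singular locus of $\overline Z$ and the closure of $\overline Z\setminus Z$. What remains is a smooth dense invariant open subset $Z_Y$ of $Y$, contained in $Z$. Lemma \ref{lem_resolution} embeds $Z_Y$ in a smooth $\fa$-variety $\tilde Y$ mapping equivariantly to $X$, and $r\geqslant2k$ on $\tilde Y$ by Lemma \ref{lem_monotone}.

Lemma \ref{lem_generic} and Proposition \ref{prop_doubling} provide a dense invariant open subset $U_Y\subset Z_Y$ whose class $\csm_k$ vanishes in $\tilde Y$, hence in $X$. The sets $U_Y$ are disjoint. Their complement in $Z$ is invariant, constructible and of smaller dimension, and we conclude by (C1). \qed

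\section{Orbits of one-dimensional sheaves}\label{section_orbits}

\subsection{Statement}

In this Section, $S$ is a del Pezzo surface or a projective K3 surface, and $M$ is as in Section \ref{sheaf_side}. It is smooth in the K3 case as well \cite[\S 6.1]{HL}. Let $q\colon\cC\to B=|\beta|$ be the universal curve and let $\fa\coloneqq R^1q_*\cO_{\cC}$.

\begin{prop}\label{prop_orbits}
The moduli space $M$ is an $\fa$-variety whose orbits in $M_C$ are those of $\Pic^0(C)$ acting by tensor product. Let $F\in M_C$.
\begin{itemize}
\item[(i)] We have $r(F)\geqslant2a(C)$.
\item[(ii)] If $C$ is reduced, then $r(F)=b_1(C')$, where $f\colon C'\to C$ is the partial normalization such that $\mathcal End(F)=f_*\cO_{C'}$.
\item[(iii)] If $C$ is integral and $\tilde C\to S$ is an immersion, then $r(F)=2a(C)$ if and only if $F\in P_C$.
\end{itemize}
\end{prop}

\begin{prop}\label{prop_genus}
Let $S$ be a del Pezzo surface, assume that $(S,\beta,g)$ is not exceptional, and let $\Lambda\subset|\beta|$ be general of codimension $n$. Every $C\in\Lambda$ satisfies $a(C)\geqslant g$. If $a(C)=g$, then $C$ is integral and $\tilde C\to S$ is an immersion.
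\end{prop}

\subsection{Proof of Proposition \ref{prop_orbits}}

A section $v$ of $\fa$ over an affine open set $B'$ defines a line bundle $L_v$ on $\cC_{B'}\times\operatorname{Spec}\C[\epsilon]/\epsilon^2$, trivial for $\epsilon=0$. A family of sheaves is annihilated by its Fitting ideal, so it can be tensored with $L_v$. The result is a first order deformation which is locally trivial, hence flat and with unchanged Fitting support. This defines a vertical vector field on $\pi^{-1}(B')$, depending $\cO_B$-linearly on $v$. The fiber of $\fa$ at $C$ is the Lie algebra $H^1(C,\cO_C)$ of $\Pic^0(C)$, and over $C$ our fields generate the action of this group. So they commute, and the orbits are as stated.

(i) Let $\nu_i\colon\tilde C_i\to C$ be the normalizations of the components of $C_{\mathrm{red}}$. The pull-back
\[ \varphi\colon\Pic^0(C)\to\prod_i\Pic^0(\tilde C_i)\]
is surjective, since it is so on Lie algebras. The quotient of $\nu_i^*F$ by its torsion is a vector bundle of rank $e_i>0$. If $F\otimes L\simeq F$, taking determinants shows that $\nu_i^*L^{e_i}$ is trivial. So $\varphi$ maps the stabilizer of $F$ to a finite group, and the orbit has as a quotient an abelian variety of dimension $a(C)$.

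(ii) We follow \cite[\S 2]{Bea}. The sheaf $F$ is torsion-free of rank one on $C$, and $\mathcal Hom(F,F\otimes L)=f_*f^*L$. A section of this sheaf is an isomorphism if and only if it generates $f^*L$. The stabilizer of $F$ is therefore the kernel of the surjection $\Pic^0(C)\to\Pic^0(C')$. The orbit is $\Pic^0(C')=H^1(C',\cO)/H^1(C',\Z)$, whose first Betti number is $b_1(C')$.

(iii) We have
\[ b_1(C')=2a(C)+\sum_{y\in C'}(s_y-1)\,,\]
where $s_y$ is the number of branches at $y$. The finite map $\tilde C\to C'$ is unramified, so it is an isomorphism near every point with $s_y=1$. Hence $b_1(C')=2a(C)$ if and only if $C'=\tilde C$. This happens exactly when $F$ comes from a line bundle on $\tilde C$. \qed

\subsection{Proof of Proposition \ref{prop_genus}}

We use the bound of Arbarello and Cornalba \cite{AC}, see also \cite[\S 2]{CH}. Let $V$ be an irreducible subvariety of a linear system, made of integral curves of geometric genus $h$. Let $\nu\colon\tilde C\to S$ be the normalization of a general member, and let $\Delta$ be the zero divisor of $d\nu$. Then
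\begin{equation}\label{eq_ac}
\dim V\leqslant h^0\big(\tilde C,\omega_{\tilde C}\otimes\nu^*K_S^{-1}(-\Delta)\big)\,.
\end{equation}

\begin{lem}\label{lem_severi}
If $S$ is del Pezzo and $w=-K_S\cdot C$, then $\dim V\leqslant w-1+h$, and equality with $w\geqslant2$ forces $\Delta=0$. If $S$ is K3, then $\dim V\leqslant h$, and equality with $h\geqslant1$ forces $\Delta=0$.
\end{lem}

\begin{proof}
The space of sections of $\omega_{\tilde C}\otimes\nu^*K_S^{-1}$ has dimension $w-1+h$ in the first case and $h$ in the second. This line bundle is globally generated if $w\geqslant2$, respectively $h\geqslant1$. Now apply \eqref{eq_ac}.
\end{proof}

Write a member of $|\beta|$ as $C=\sum_{i=1}^sm_iC_i$, with $C_i$ integral of geometric genus $h_i$ and $w_i=-K_S\cdot C_i>0$. Fixing the multiplicities, classes and genera splits $|\beta|$ into finitely many constructible pieces. By Lemma \ref{lem_severi}, such a piece has dimension at most $\sum_i(w_i-1+h_i)$. If it meets $\Lambda$, this number is at least $n=\sum_im_iw_i-1+g$, that is,
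\[ a(C)-g\geqslant(s-1)+\sum_{i=1}^s(m_i-1)w_i\,.\]
So $a(C)\geqslant g$, and equality forces $C$ to be integral. In that case $C$ is a general point of an $n$-dimensional component of $V_{g,\beta}$, and Lemma \ref{lem_severi} shows that it is immersed if $-K_S\cdot\beta\geqslant2$.

If $-K_S\cdot\beta=1$, adjunction and the Hodge index theorem leave two possibilities. Either $C$ is a $(-1)$-curve, or $K_S^2=1$ and $C\in|-K_S|$. In the second case $C$ is smooth or nodal, as we are not in the exceptional case. \qed

\section{End of the proof of Theorem \ref{thm_main}}\label{section_end}

Assume first that $(S,\beta,g)$ is not exceptional. By Lemma \ref{lem_smooth} and Bertini's theorem, $X$ is smooth of pure dimension $\beta^2+1-n=2\delta+g$, or empty. It is a closed invariant subvariety of $M$. By Propositions \ref{prop_orbits} and \ref{prop_genus}, we have $r\geqslant2g$ on $X$, with equality exactly on the disjoint union of the $P_C$, for $C$ in the finite set $V_{g,\beta}\cap\Lambda$.

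Theorem \ref{thm_localization} for $k<g$ and $Z=X$ gives $c_j(T_X)=0$ for $j>2\delta$. For $k=g$ and $Z=X\setminus\bigsqcup_CP_C$, it gives
\[ c_{2\delta}(T_X)\cap[X]=\csm_g(X)=\sum_C\csm_g(P_C)=\sum_C[P_C]\,,\]
which is \eqref{eq_cycles}.

The normal bundle of $X$ in $M$ is $\pi^*\cO(1)^{\oplus n}$, so the direct image of $c(T_X)\cap[X]$ in $M$ is $c(T_M)(H/(1+H))^n\cap[M]$. We pair it with $\Theta^g$. By \eqref{eq_cycles}, Lemma \ref{lem_theta} and \eqref{eq_degree}, the result is $g!\,N_{g,\beta}$. This proves \eqref{eq_numbers}.

In the exceptional case $n=g=0$, and the integral is the Euler characteristic of $M$. Each $C\in|-K_S|$ is integral of arithmetic genus one, so $M_C\simeq C$. Hence $M$ has the Euler characteristic of a rational elliptic surface, which is $12=N_{0,\beta}$. \qed

\begin{proof}[Proof of Corollary \ref{cor_quiver}]
The subvariety $M\subset\cQ$ has class $c_{\mathrm{top}}(R)$ and normal bundle $R$. The determinant of the universal complex is the line bundle of the Fitting support, and restricting it to a point of $\PP^2$ gives $H=h$. The same complex gives $\lambda(u)=(m\,v_3-(m+d)\,v_1)/d$ for
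\[ u=\frac md[\cO]-\frac{m+d}{d}[\cO(-1)]\,,\]
because $R\Gamma(F)=V_3$ and $R\Gamma(F(-1))=V_1$. This class $u$ has rank $-1$ and satisfies $\chi(F\otimes u)=0$, so \eqref{eq_numbers} applies.
\end{proof}

\section{Lagrangian fibrations and K3 surfaces}\label{section_lagrangian}

\subsection{Proof of Theorem \ref{thm_lagrangian}}

Let $\sigma$ be the symplectic form. Since the general fiber is Lagrangian, functions pulled back from $B$ Poisson commute. Their Hamiltonian fields make $M$ into an $\fa$-variety with $\fa=\Omega^1_B$.

We recall Matsushita's argument \cite{Mat} that $\sigma$ pulls back to zero on any smooth projective variety $Y$ mapping into a fiber. The sheaf $R^2\pi_*\cO_M=R^2\pi_*\omega_M$ is torsion-free \cite{Kol}. Its section defined by $\bar\sigma\in H^2(M,\cO_M)$ vanishes generically, hence everywhere. So $\bar\sigma$ pulls back to zero in $H^2(Y,\cO_Y)$, and Hodge theory concludes.

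The following is a form of $\delta$-regularity \cite{Ngo}.

\begin{lem}\label{lem_regular}
Let $T\subset B$ be an irreducible closed subvariety of dimension $l$. Then $r\geqslant2l$ over a dense open subset of $T$.
\end{lem}

\begin{proof}
Cut $\pi^{-1}(T)$ into finitely many smooth irreducible invariant locally closed subsets. It is enough to treat one of them, $Z$, which dominates $T$. Let $\tilde Z$ be a smooth compactification given by Lemma \ref{lem_resolution}, and let $b$ be a smooth point of $T$ over which $\tilde Z\to T$ is smooth. The pull-back of $\sigma$ vanishes on $\tilde Z_b$. So, for $\xi\in T_bT$, contracting $\sigma$ with any local lift of $\xi$ gives a well-defined holomorphic $1$-form $\alpha_\xi$ on $\tilde Z_b$. Its value on the Hamiltonian field of a function $f$ is the constant $\pm df(\xi)$.

Choose $l$ functions inducing local coordinates on $T$ at $b$. Their Hamiltonian fields have linearly independent images in the Lie algebra of the Albanese variety of each component of $\tilde Z_b$. Every orbit in $\tilde Z_b$ therefore has an abelian variety of dimension at least $l$ as a quotient. This applies in particular to the orbits contained in $Z$.
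\end{proof}

By Lemma \ref{lem_regular}, the closure $B_k$ of $\pi(\{r\leqslant2k+1\})$ has dimension at most $k$. So $\Lambda$ misses $B_{k-1}$ and meets $B_k$ in a finite set. On the smooth variety $X_k=\pi^{-1}(\Lambda)$ we then have $r\geqslant2k$, and $r>2k$ away from finitely many fibers. Theorem \ref{thm_localization} shows that $\csm_k$ vanishes for every other fiber, and that
\begin{equation}\label{eq_xk}
\csm_i(X_k)=0\ \text{ for }i<k\,,\qquad\csm_k(X_k)=\sum_{b\in\Lambda}\csm_k(\pi^{-1}(b))\,.
\end{equation}
It remains to check that, for $j\geqslant2p-2k$, we have in $M$
\begin{equation}\label{eq_push}
H^kc_j(T_M)\cap[M]=\csm_{2p-k-j}(X_k)\,.
\end{equation}
We use descending induction on $k$, the case $k>p$ being trivial. The right-hand side is Poincar\'e dual to the codimension $k+j$ part of $c(T_M)(H/(1+H))^k$. This part differs from $H^kc_j(T_M)$ by multiples of the classes $H^{k+i}c_{j-i}(T_M)$ with $i\geqslant1$. As $j-i>2p-2(k+i)$, these classes vanish by \eqref{eq_push} and \eqref{eq_xk} for $k+i$. Taking $j=2p-2k$ proves the Theorem. \qed

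\subsection{K3 surfaces}

Let $S$ be a projective K3 surface, and let $\beta$ be an ample class, not necessarily primitive, represented by a smooth curve of genus $p$. Take $\chi=1$ and a general polarization. Then $M$ is deformation equivalent to the Hilbert scheme $S^{[p]}$ \cite{Yos}, and $\pi\colon M\to|\beta|=\PP^p$ is a Lagrangian fibration. For $C\in|\beta|$ with $a(C)=g$, define the weight
\[ \mu(C)\coloneqq\frac1{g!}\big\langle\Theta^g,\csm_g(M_C)\big\rangle\,.\]
For $g=0$ this is Beauville's weight, the Euler characteristic of $M_C$. Define integers $K_{g,p}$ by the series of \cite{BL}:
\[ \sum_pK_{g,p}\,t^p=\Big(\sum_{l\geqslant1}\sum_{e\mid l}le\,t^l\Big)^g\prod_{l\geqslant1}(1-t^l)^{-24}\,.\]

\begin{thm}\label{thm_k3}
Let $0\leqslant g\leqslant p$ and let $\Lambda\subset|\beta|$ be a general linear subspace of codimension $g$. There are finitely many $C\in\Lambda$ with $a(C)=g$, and
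\[ \sum_{C\in\Lambda,\ a(C)=g}\mu(C)=\frac1{g!}\int_Mc_{2p-2g}(T_M)\,H^g\,\Theta^g=K_{g,p}\,.\]
If $g\geqslant1$, each integral curve in this sum has weight $1$. The weight of a reduced nodal curve is the number of spanning trees of its dual graph.
\end{thm}

\begin{proof}
By Lemma \ref{lem_severi}, the curves with $a(C)=g$ form a family of dimension at most $g$, so finitely many lie in $\Lambda$. For the same reason, no member of $\Lambda$ has $a(C)<g$. If $a(C)>g$, then $\csm_g(M_C)=0$ by Proposition \ref{prop_orbits}(i) and Theorem \ref{thm_localization}. The first equality now follows from Theorem \ref{thm_lagrangian}.

Let $\mathsf q$ be the Beauville-Bogomolov form. Theorem 4.2 of \cite{COT} states that
\begin{equation}\label{eq_fujiki}
\int_Mc_{2p-2g}(T_M)\,\alpha^{2g}=\frac{(2g)!}{g!\,2^g}\,K_{g,p}\,\mathsf q(\alpha)^g
\end{equation}
for all $\alpha\in H^2(M)$. We have $\mathsf q(H)=0$ because $H^{2p}=0$. Put $\alpha=sH+\gamma$ and take the coefficient of $s^g$ to get
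\[ \int_Mc_{2p-2g}(T_M)\,H^g\gamma^g=g!\,K_{g,p}\,\mathsf q(H,\gamma)^g\,.\]
For $g=p$, this reads $\int_{M_C}\gamma^p=p!\,\mathsf q(H,\gamma)^p$ for $C$ smooth. Hence $\mathsf q(H,\Theta)=\pm1$ by Lemma \ref{lem_theta}. If $\omega$ is ample on $M$, then $\mathsf q(H,\omega)>0$ and
\[ p!\,\mathsf q(H,\Theta)\,\mathsf q(H,\omega)^{p-1}=\int_{M_C}\Theta\,\omega^{p-1}>0\,.\]
So $\mathsf q(H,\Theta)=1$, which gives the second equality.

For $g\geqslant1$, an integral curve in the sum is immersed by Lemma \ref{lem_severi}. Then $\csm_g(M_C)=[P_C]$ by Proposition \ref{prop_orbits}(iii) and Theorem \ref{thm_localization}, and $\mu(C)=1$.

Finally let $C$ be reduced and nodal. A stable sheaf on $C$ comes from a line bundle on a connected partial normalization $C'$. By Proposition \ref{prop_orbits}(ii), it has $r=2g$ if and only if the dual graph of $C'$ is a spanning tree of that of $C$. On such a $C'$, stability says that, at each node, the degree on one side lies in a given interval of length one with non-integral endpoints. So exactly one multidegree is stable. The corresponding orbit is the product of the Jacobians of the components of $C'$. The computation of Lemma \ref{lem_theta} shows that $\Theta$ restricts to the product principal polarization, so each spanning tree contributes $1$.
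\end{proof}

When $\beta$ generates $\Pic(S)$, all curves are integral. The first equality, which uses neither \cite{BL} nor \cite{COT}, then explains why the Fujiki constants in \eqref{eq_fujiki} count curves. For imprimitive $\beta$, we do not claim that the weights $\mu$ are the local contributions to Gromov-Witten invariants.

\section{Examples}\label{section_examples}

\subsection{Plane cubics}
For $d=3$, the space $M$ is the universal cubic in $\PP^9\times\PP^2$. For $g=1$, the variety $X$ is one smooth cubic and $\int_X\Theta=1$. For $g=0$, it is a rational elliptic surface, and \eqref{eq_cycles} says that $c_2(T_X)$ is represented by the $12$ nodes of the singular fibers.

\subsection{Plane quartics}
For $d=4$, the space $M$ has dimension $17$. Theorem \ref{thm_main} and the known Severi degrees \cite{CH} give the following table.
\begin{center}
\begin{tabular}{c|c|c|l}
$g$ & $\dim X$ & last non-zero Chern class & represented by\\ \hline
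$3$ & $3$ & $c_0$ & $1$ abelian threefold\\
$2$ & $4$ & $c_2$ & $27$ abelian surfaces\\
$1$ & $5$ & $c_4$ & $225$ elliptic curves\\
$0$ & $6$ & $c_6$ & $620$ points
\end{tabular}
\end{center}
In the last row, $\Lambda$ also contains $55$ unions of a line and a smooth cubic. They have three nodes, but $a(C)=1$, so they do not contribute.

\subsection{An imprimitive class on a K3 surface}
Let $S\to\PP^2$ be the double cover branched along a general sextic, and let $\beta$ be twice the pull-back of a line. Then $p=5$ and $|\beta|$ is the space of conics.

For $g=4$, we have $K_{4,5}=48$. A general pencil contains $42$ conics tangent to the sextic, each of weight $1$. It also contains $3$ line pairs. The preimage of a line pair is a union of two genus $2$ curves meeting at two points, so it has weight $2$. Indeed $48=42+2\cdot3$.

For $g=3$, we have $K_{3,5}=900$. The dual of the sextic has degree $30$, so a general net contains $90$ line pairs with one line tangent to the sextic, each of weight $2$. Theorem \ref{thm_k3} therefore gives $900-2\cdot90=720$ conics in the net which are tangent to the sextic at two points. This agrees with the formula of de Jonqui\`eres for a net of degree $12$ on a curve of genus $10$.

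\end{document}
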